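\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{pro}{Property}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cA{\mathcal{A}}
\def\eps{\varepsilon}
\def\II{\mathrm{II}}
\DeclareMathOperator{\curv}{curv}

\title{Shortest-Path Distances in Random Neighborhood Graphs,\\ their Optimality and their Exact Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how well shortest paths in a neighborhood graph on $n$ random points approximate the intrinsic distance on the $d$-dimensional set the points are drawn from. On sets of positive reach, the relative error at the best radius is $O((\log n/n)^{2/(2d-1)})$, and no estimator has a better worst-case rate. The best rate known before was $(\log n/n)^{1/d}$. On a closed submanifold we identify the leading term of the error, uniformly in the endpoints, for ball graphs and nearest-neighbor graphs. It is the integral along the path of a universal function of density and curvature. We also show that curvature-constrained graph distances converge whether or not the constraint is active, and we locate the radius at which they break down.
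\end{abstract}

\tableofcontents

\section{Introduction}

When a set is known only through a sample, the standard way to find a shortest path on it is to join nearby sample points and search the resulting graph. This is the first stage of {\sf Isomap} in manifold learning (Tenenbaum et al., 2000), and it is how probabilistic roadmaps plan the motion of a robot (Karaman and Frazzoli, 2011). Arias-Castro and Le Gouic (2019) ask how close the outcome is to the truth, with and without a constraint on curvature. They bound the error in terms of the covering radius $\eps$ of the sample.

We answer this question for $n$ independent points on a set $S$ of dimension $d\ge2$. Let $\delta$ be the intrinsic distance on $S$, and let $\Delta_r$ be the distance in the graph whose edges are the segments of length at most $r$ between sample points. The covering radius, which is of order $(\log n/n)^{1/d}$, turns out to be the wrong yardstick. A path may place its next vertex anywhere along a stretch of length comparable to $r$, and it pays only for moving sideways. What matters is the width $h$ at which \emph{tubes} of length $r$ start to contain sample points, given by $nrh^{d-1}\asymp1$. Zigzags lengthen a path by a fraction $(h/r)^2=(nr^d)^{-2/(d-1)}$, and replacing arcs with chords shortens it by a fraction $r^2$. The two effects balance at $r\asymp n^{-1/(2d-1)}$, and this scale governs all our results.

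\subsection{Shortest paths}

Bernstein et al.\ (2000) bound the relative error of $\Delta_r$ by a multiple of $r^2+\eps/r$, and Arias-Castro and Le Gouic (2019) do so under weaker assumptions. For a random sample this gives the rate $(\log n/n)^{2/(3d)}$; see also Aaron and Bodart (2018). The term $\eps/r$ was improved to $(\eps/r)^2$ by Arias-Castro, Javanmard and Pelletier (2020) when $S$ is isometric to a convex set, and by Taupin (2026) for all sets of positive reach. The resulting rate $(\log n/n)^{1/d}$ is the best we know of for any estimator on that class. Taupin (2026) also proves a minimax lower bound of order $n^{-2/(2d-1)}$ and leaves the gap open. On the smaller class of closed $C^k$ submanifolds, estimators that first reconstruct $S$ achieve $(\log n/n)^{k/d}$ (Arias-Castro and Chau, 2020, for $k=2$; Aamari et al., 2023).

In Section~\ref{sec:rate} we close the gap. The minimax rate on sets of positive reach is $(\log n/n)^{2/(2d-1)}$, logarithm included, and the plain graph distance attains it (Theorems~\ref{thm:upper} and~\ref{thm:lower}). The use of long thin regions goes back at least to D\'iaz et al.\ (2016), who count hops in a random geometric graph on a square.

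\subsection{The exact error}

Our main result is in Section~\ref{sec:exact}. Let $S$ be a closed submanifold sampled with density $f$. If $x$ and $x'$ are joined by a unique shortest path $\gamma$, with curvature $\kappa$ in the ambient space, then
\begin{equation}\label{intro}
\Delta_r(x,x')=\delta(x,x')+\int_\gamma\Psi\Big((nfr^d)^{-2/(d-1)},\,r^2\kappa^2\Big)+o_P\Big((nr^d)^{-2/(d-1)}+r^2\Big).
\end{equation}
The function $\Psi$ depends only on $d$. It is the time constant of a directed first-passage model. Theorem~\ref{thm:main} gives this expansion uniformly over all pairs, with a power saving in the remainder, for all radii from a constant multiple of $(\log n/n)^{1/d}$ up to any negative power of $n$. It follows that, outside one exceptional case, the best additive error over all radii is of exact order $n^{-2/(2d-1)}$. For nearest-neighbor graphs the zigzag term is a mere dilation, and removing it gives a polynomially smaller error.

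The closest results we know of are laws of large numbers on manifolds, for power-weighted paths (Hwang et al., 2016) and for hop counts (Dubin et al., 2026). They identify the limit of a rescaled distance by gluing local first-passage estimates, and we follow that general plan. Here the limit is simply $\delta$. First-passage percolation appears at the next order, after an anisotropic rescaling under which the curvature of $S$ survives.

\subsection{Curvature-constrained shortest paths}

Paths of bounded curvature were introduced by Dubins (1957). Arias-Castro and Le Gouic (2019) define a graph version. They bound it from above by the continuous version when $\eps\ll r^2$, which for a random sample means $r\gg(\log n/n)^{1/(2d)}$. Their bound in the other direction assumes that the shortest paths on $S$ already obey the constraint.

In Section~\ref{sec:curv} we prove convergence without that assumption, and without any smoothness of $S$, as soon as $r\gg(\log n/n)^{1/(2d-1)}$. Below a constant multiple of $n^{-1/(2d-1)}$, the graph distance between fixed points is infinite with high probability.

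\section{Preliminaries}

This section fixes the notation and the assumptions, and proves a lemma on tubes that is used in all later sections.

\paragraph{Notation}
Throughout, $d\ge2$ is an integer and $m=d-1$. We write $B(x,s)$ for the open ball of $\R^D$, $v_k$ for the volume of the unit ball of $\R^k$, and $\Lambda$ for length. The letter $C$ denotes a constant that may change at each appearance. Curves have unit speed unless we say otherwise.

\paragraph{Sets}
The set $S\subset\R^D$ is compact, and $\delta(x,x')$ is the least length of a curve in $S$ from $x$ to $x'$. It has reach at least $\tau$ if every point at distance less than $\tau$ from $S$ has a unique nearest point in $S$ (Federer, 1959).

\begin{pro}\label{pro:reach}
The set $S$ is connected and has reach at least $\tau>0$.
\end{pro}

\begin{lem}[Boissonnat et al., 2019, Th 1]\label{lem:blw}
If $S$ has reach at least $\tau$, and $x,x'\in S$ satisfy $\|x-x'\|<2\tau$, then $\delta(x,x')\le2\tau\arcsin(\|x-x'\|/2\tau)$.
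\end{lem}

In particular,
\begin{equation}\label{chord}
\delta(x,x')\le\big(1+\|x-x'\|^2/\tau^2\big)\|x-x'\|\quad\text{when }\|x-x'\|\le\tau.
\end{equation}
In the other direction we use the following known criterion.

\begin{lem}\label{lem:mid}
If the midpoint of any $x,x'\in S$ is within $\|x-x'\|^2/8$ of $S$, then $S$ has reach at least $1$.
\end{lem}

\begin{proof}
Suppose $z$ has two nearest points $x\ne x'$, at distance $s$. Their midpoint is at distance $(s^2-\|x-x'\|^2/4)^{1/2}\le s-\|x-x'\|^2/(8s)$ from $z$. Hence $s\le s-\|x-x'\|^2/(8s)+\|x-x'\|^2/8$, so $s\ge1$.
\end{proof}

\paragraph{Curves}
A curve has curvature at most $\kappa$ if its derivative is $\kappa$-Lipschitz. Such a curve satisfies $\|\gamma(s)-\gamma(t)\|\ge\frac2\kappa\sin(\kappa|s-t|/2)$ for $|s-t|\le\pi/\kappa$ (Bernstein et al., 2000), and therefore
\begin{equation}\label{arc}
\|\gamma(s)-\gamma(t)\|\ge|s-t|-\kappa^2|s-t|^3/24\quad\text{when }|s-t|\le1/\kappa.
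\end{equation}
By Lemma~\ref{lem:blw}, shortest paths on a set with Property~\ref{pro:reach} satisfy \eqref{arc} with $\kappa=1/\tau$.

\paragraph{Samples}
The sample $\cX=\{X_1,\dots,X_n\}$, $n\ge2$, is drawn independently from a distribution $P$ with support $S$.

\begin{pro}\label{pro:mass}
There are $\lambda,\tau>0$ such that $P(B(x,s))\ge\lambda s^d$ for all $x\in S$ and $s\le\tau$.
\end{pro}

\begin{lem}\label{lem:tube}
Assume Property~\ref{pro:mass}. Let $\gamma:[0,\ell]\to S$ satisfy \eqref{arc}, and let $r\le\min(\ell,\tau,1/\kappa)$ and $h\le r/100$. With probability at least $1-(5\ell/r)\exp(-\lambda nrh^m/40)$, there are times $0=t_0<\dots<t_k=\ell$ and sample points $x_1,\dots,x_{k-1}$ such that
\[
r/10\le t_j-t_{j-1}\le r/3,\qquad\|x_j-\gamma(t_j)\|\le h.
\]
The polygonal line $(\gamma(0),x_1,\dots,x_{k-1},\gamma(\ell))$ then has edges of length at most $r/2$, and its length is at most $(1+C\kappa h+Ch^2/r^2)\ell$, with $C$ universal.
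\end{lem}

\begin{proof}
Let $k=\lceil4\ell/r\rceil$, so that $r/5\le\ell/k\le r/4$. For $0<j<k$, let $I_j$ be the set of times within $r/25$ of $j\ell/k$. It contains at least $r/(40h)$ times spaced $3h$ apart. By \eqref{arc}, the balls of radius $h$ around their images are disjoint, so their union has probability at least $\lambda rh^m/40$. A union bound over $j$ gives $t_j\in I_j$ and $x_j$ as required. The edges have length at most $r/3+2h\le r/2$.

The length estimate is of the kind used by Taupin (2026). Put $w_j=\gamma(t_j)-\gamma(t_{j-1})$, $u_j=w_j/\|w_j\|$ and $z_j=x_j-\gamma(t_j)$, with $z_0=z_k=0$. By \eqref{arc}, $\|w_j\|\ge r/11$ and
\[
\|w_j\|\|w_{j+1}\|\|u_j-u_{j+1}\|^2=(\|w_j\|+\|w_{j+1}\|)^2-\|w_j+w_{j+1}\|^2\le\kappa^2r^4/12,
\]
so $\|u_j-u_{j+1}\|\le C\kappa r$. For any vector $z$, we have $\|w_j+z\|\le\|w_j\|+\langle u_j,z\rangle+\|z\|^2/(2\|w_j\|)$. Take $z=z_j-z_{j-1}$ and sum by parts. The length is at most
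\[
\ell+\sum_{j=1}^{k-1}\langle u_j-u_{j+1},z_j\rangle+Ckh^2/r\le\ell+Ck(\kappa rh+h^2/r).\qedhere
\]
\end{proof}

\paragraph{Probability}
We use two standard tools. If a function $F$ of $N$ independent random elements changes by at most $c$ when one of them is changed, then $\P(|F-\E F|>u)\le2\exp(-2u^2/(Nc^2))$ (McDiarmid, 1989). For a Poisson process $\Pi$ with intensity measure $\nu$, the Mecke formula says that the sum of $F(z_1,\dots,z_k,\Pi)\ge0$ over $k$-tuples of distinct points of $\Pi$ has expectation $\int\E F(z_1,\dots,z_k,\Pi\cup\{z_1,\dots,z_k\})\,{\rm d}\nu^k$ (Last and Penrose, 2018, Th 4.4).

\section{Shortest paths and their rate of approximation}\label{sec:rate}

We bound the error of the graph distance in Section~\ref{sec:upper}, and show in Section~\ref{sec:lower} that no method improves on that bound.

\subsection{Approximation by a neighborhood graph}\label{sec:upper}

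For $x,x'\in S$, let $\Delta_r(x,x')$ be the least length of a polygonal line from $x$ to $x'$ whose interior vertices are in $\cX$ and whose edges have length at most $r$. On the sample, this is the usual distance in the $r$-ball graph.

\begin{thm}\label{thm:upper}
Assume Properties~\ref{pro:reach} and~\ref{pro:mass}. There is $C$, depending only on $(d,\lambda,\tau)$, such that if $C\log n/n\le r^d\le1/C$, then with probability at least $1-1/n$,
\[
|\Delta_r(x,x')-\delta(x,x')|\le C\Big[r^2+\Big(\frac{\log n}{nr^d}\Big)^{2/(d-1)}\Big]\delta(x,x'),\quad\forall x,x'\in S.
\]
For $r=(\log n/n)^{1/(2d-1)}$, both terms in the bracket equal $(\log n/n)^{2/(2d-1)}$.
\end{thm}

\begin{proof}
Applying \eqref{chord} to each edge gives $\delta\le(1+r^2/\tau^2)\Delta_r$. If $\|x-x'\|\le r$, then $\Delta_r(x,x')\le\delta(x,x')$. It remains to bound $\Delta_r$ from above when $\|x-x'\|>r$.

By Property~\ref{pro:mass}, $S$ has an $s$-net of size at most $Cs^{-d}$ for each $s\le\tau$. Taking $s=\tau/2$, connectedness and \eqref{chord} show that $\delta\le C$. Let $Z$ be an $r^3$-net, of size at most $Cn^3$, and define $h$ by $nrh^m=K\log n$. Apply Lemma~\ref{lem:tube}, with $r/2$ in place of $r$, to a shortest path between each pair of points of $Z$ that are at least $r/2$ apart. If $K$ is a large constant, all these applications succeed with probability at least $1-1/n$. The condition $h\le r/200$ follows from the lower bound on $r$.

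Now take the line obtained for the net points nearest to $x$ and $x'$, and move its endpoints to $x$ and $x'$. Its edges still have length at most $r$, and its length is at most $(1+Ch+Ch^2/r^2)\delta(x,x')+Cr^3$. We conclude with $\delta(x,x')>r$ and $h\le r^2+h^2/r^2$.
\end{proof}

\begin{rem}
The radius need not be tuned if a lower bound $\tau$ on the reach is known. Give each edge of length $s\le\tau$ the weight $s+s^3/\tau^2$. By \eqref{chord}, the resulting distance lies between $\delta$ and $(1+r^2/\tau^2)\Delta_r$ for every $r\le\tau$. It therefore attains the same rate without knowledge of $d$ or $\lambda$.
\end{rem}

\subsection{Approximation by any method}\label{sec:lower}

The exponent in the next bound is due to Taupin (2026, Th 4.6). We add the logarithm, and we only ask the estimator for the distances between sample points.

\begin{thm}\label{thm:lower}
Let $D\ge d$, $\tau=1$ and $\lambda\le v_d(4\sqrt d)^{-d}$. There is $c>0$, depending only on $d$, such that for any estimators $\hat\delta_{ij}$ based on the sample,
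\[
\liminf_{n\to\infty}\ \sup_P\ \P\Big(\max_{i\ne j}\Big|\frac{\hat\delta_{ij}}{\delta(X_i,X_j)}-1\Big|>c\Big(\frac{\log n}n\Big)^{2/(2d-1)}\Big)\ge\frac12,
\]
where the supremum is over the nonatomic distributions with Properties~\ref{pro:reach} and~\ref{pro:mass}.
\end{thm}

\begin{proof}
Take $n$ large. Write the points of $S_0=[0,1]^d$ as $(t,y)$ with $y\in[0,1]^m$, and let $|y|_1=\sum_iy_i$. Define $\ell$ by $\ell^{2d-1}=\log n/(8dn)$, and put $h=\ell^2/8$ and $N=\lfloor1/(4\ell)\rfloor-1$. For $1\le j\le N$, we dent an edge of the cube by setting
\[
\varphi_j(t)=h\big(1-(t/\ell-4j)^2\big)_+^2,\qquad S_j=\{(t,y)\in S_0:|y|_1\ge\varphi_j(t)\}.
\]
Let $P_j$ be uniform on $S_j$, and put $\varphi_0=0$.

\medskip\noindent{\em Claim 1: each $P_j$ has the two properties.}
Since $\varphi_j'$ is $1$-Lipschitz, the midpoint of $x,x'\in S_j$ violates the constraint by at most $\|x-x'\|^2/8$. Raising $y_1$ by the amount of the violation brings it into $S_j$, so Lemma~\ref{lem:mid} applies. Let $B_0$ be the $d$-dimensional ball of radius $1/4$ at the center of the cube. For $x=(t,y)\in S_j$, $z\in B_0$ and $\sigma\in[0,1]$, the point $(t',y')=(1-\sigma)x+\sigma z$ satisfies
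\[
|y'|_1\ge(1-\sigma)\varphi_j(t)+\sigma/4\ge\varphi_j(t)+\sigma\|\varphi_j'\|_\infty\ge\varphi_j(t'),
\]
so it is in $S_j$. Thus $S_j$ is connected. Taking $\sigma=s/\sqrt d$ shows that $S_j\cap B(x,s)$ contains a $d$-dimensional ball of radius $s/(4\sqrt d)$.

\medskip\noindent{\em Claim 2: the dent cannot be detected.}
The dents $S_0\setminus S_j$ are disjoint and have a common volume $v\le2\ell h^m\le\ell^{2d-1}$. The likelihood ratio $L_j$ of $P_j^n$ to $P_0^n$ is $(1-v)^{-n}$ if dent $j$ is empty, and $0$ otherwise. Under $P_0$, we have $\E L_jL_k\le1$ for $j\ne k$, and $\E L_j^2\le e^{2nv}\le n^{1/(4d)}$. The average of the $L_j$ thus has mean $1$ and variance at most $n^{1/(4d)}/N\to0$. Hence any test satisfies $\P_0(\text{reject})+\max_{j\ge1}\P_j(\text{accept})\ge1-o(1)$.

\medskip\noindent{\em Claim 3: the dent changes a distance between sample points.}
The two sets $\{\ell\le\pm(t-4j\ell)\le2\ell,\ |y|_1\le h/2\}$ have $P_j$-probability of order $\log n/n$. With probability tending to one they contain sample points $x$ and $x'$, and $\|x-x'\|\le5\ell$. A curve in $S_j$ from $x$ to $x'$ passes through a point $z$ with $t=4j\ell$, where $|y|_1\ge h$. This point is at distance at least $h/(2\sqrt m)$ from the segment $[x,x']$. With $s=\|x-z\|+\|z-x'\|$, the bisector of the triangle $xzx'$ at $z$ has squared length
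\[
\|x-z\|\|z-x'\|\big(1-\|x-x'\|^2/s^2\big)\le\big(s^2-\|x-x'\|^2\big)/4.
\]
Therefore $\delta(x,x')^2\ge\|x-x'\|^2+h^2/m$. This gives $\delta(x,x')\ge(1+3\eta)\|x-x'\|$, with $\eta=\ell^2/C$.

\medskip
Consider the test that rejects when $\hat\delta_{ik}>(1+\eta)\|X_i-X_k\|$ for some pair. Suppose all relative errors are at most $\eta$. Then the test accepts under $P_0$, because $S_0$ is convex, and it rejects under $P_j$ on the event of Claim~3. The result now follows from Claim~2.
\end{proof}

\section{Shortest paths and their exact error}\label{sec:exact}

We now compute the leading term of the error on a smooth surface. Section~\ref{sec:model} constructs the function $\Psi$, and Section~\ref{sec:metric} uses it to correct the intrinsic metric. Section~\ref{sec:approx} shows that the graph distance follows the corrected metric, and Section~\ref{sec:conseq} draws the consequences.

\subsection{A directed model and its time constant}\label{sec:model}

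Let $a>0$ and $b\ge0$. Let $\Pi$ be a Poisson process of intensity $a^{-m/2}$ on $\R\times\R^m$, whose points $z=(t,y)$ have a time $t$ and a height $y$. A \emph{chain} is a sequence $z_0,\dots,z_k$ with increasing times and with $z_1,\dots,z_{k-1}\in\Pi$. Its steps have durations $s_j=t_j-t_{j-1}$ and slopes $(y_j-y_{j-1})/s_j$. It is \emph{admissible} if all $s_j\le1$. Its \emph{energy} and its \emph{action} are
\[
Q=\sum_j\frac{\|y_j-y_{j-1}\|^2}{2s_j}\qquad\text{and}\qquad Q-\frac b{24}\sum_js_j^3.
\]
Let $A_T$ be the least action of an admissible chain from $(0,0)$ to $(T,0)$. Here and below the minimum is attained almost surely, since chains of bounded energy stay in a bounded region.

If $\xi_j$ is the height of $z_j$ above the line through $z_0$ and $z_k$, expanding the squares gives
\begin{equation}\label{shear}
Q=\frac{\|y_k-y_0\|^2}{2(t_k-t_0)}+\sum_j\frac{\|\xi_j-\xi_{j-1}\|^2}{2s_j}.
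\end{equation}
In particular, deleting interior points increases neither the energy nor the action.

\begin{prp}\label{prp:model}
As $T\to\infty$, $A_T/T$ converges in probability to a finite constant $\Psi(a,b)$. Moreover, there is $C$, depending only on $d$, such that for $T\ge C$ the following holds with probability at least $1-\exp(-T^{1/8}/C)$. We have $A_T\ge T\Psi(a,b)-C(a+b)T^{7/8}$, and some admissible chain from $(0,0)$ to $(T,0)$, with first and last durations in $[1/9,1/4]$, has action at most $T\Psi(a,b)+C(a+b)T^{7/8}$.
\end{prp}

The proof combines concentration with approximate superadditivity, in the manner of Kesten (1993) and Alexander (1993). Howard and Newman (2001) also modify the cost of long steps to obtain concentration. Shear invariance is used as in Bakhtin et al.\ (2014), who study a related Poisson model with quadratic action.

\begin{proof}
Multiplying heights by $\sigma$ turns the model $(a,b)$ into the model $(\sigma^2a,\sigma^2b)$ and multiplies actions by $\sigma^2$. We may therefore assume $a+b=1$, so that $b\le1$ and the intensity is at least $1$.

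Fix $M\ge108$, and call a step \emph{long} if its duration $s$ exceeds $1$. The \emph{penalized action} of a chain is its energy, plus $Ms$ for each long step, minus $bs^3/24$ for each other step. Let $A^M(z,z')$ be its minimum over all chains from $z$ to $z'$. Put $A^M_T=A^M((0,0),(T,0))$ and $e_M(T)=\E A^M_T$. Then $-T/24\le A^M_T\le\min(MT,A_T)$.

\medskip\noindent{\em Step 1: concentration.}
Delete from a chain a run of interior points whose times lie in an interval of length one. Among the steps that are merged, those that are not long have total duration at most $3$, and the others were already charged at rate $M$. So
\begin{equation}\label{delete}
\text{the penalized action increases by at most }3(M+1/24)\le4M.
\end{equation}
Adding points to $\Pi$ cannot increase $A^M$. Hence changing $\Pi$ in a time slab of width one changes $A^M$ by at most $4M$. If the times of $z$ and $z'$ differ by $T\ge1$, McDiarmid's inequality gives
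\begin{equation}\label{conc}
\P\big(|A^M(z,z')-\E A^M(z,z')|>u\big)\le2\exp\big(-u^2/(16M^2T)\big).
\end{equation}
The law of $\Pi$ is invariant under translations and under the shears $(t,y)\mapsto(t,y+tv)$. By \eqref{shear},
\begin{equation}\label{mean}
\E A^M(z,z')=e_M(T)+\|y'-y\|^2/(2T)\ge e_M(T).
\end{equation}

\medskip\noindent{\em Step 2: the mean.}
Concatenating two chains and deleting the junction gives $e_M(T+T')\le e_M(T)+e_M(T')+4M$. By Fekete's lemma, $\Psi_M=\lim e_M(T)/T$ exists, and $e_M(T)\ge T\Psi_M-4M$.

For the reverse inequality, let $T\ge M$ and take an optimal chain from $(0,0)$ to $(2T,0)$. Its energy is at most $3T^2$. Cut it at time $T$ by linear interpolation, which costs at most $1/24$. Then delete the interior points within time $1$ of the cut, which costs at most $8M$. The cut has height at most $3T^2$ in norm. The two adjacent steps have duration at least $1$, hence slope at most $3T$. So the cut can be moved, at a cost of at most $8$, to a fixed $(1/T)$-net $Y$ of the ball of radius $3T^2$, with $|Y|\le T^C$. Thus
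\[
A^M_{2T}\ge\min_{y\in Y}\big[A^M((0,0),(T,y))+A^M((T,y),(2T,0))\big]-CM.
\]
By \eqref{conc}, \eqref{mean} and a union bound, $e_M(2T)\ge2e_M(T)-CM\sqrt{T\log T}$. Dividing by $2T$ and summing along $T,2T,4T,\dots$, we obtain
\begin{equation}\label{alex}
|e_M(T)-T\Psi_M|\le CM\sqrt{T\log T},\qquad T\ge M.
\end{equation}

\medskip\noindent{\em Step 3: removing long steps.}
Let $T\ge M$ and $w=\sqrt{M/108}\ge1$. Let $H$ be the following event: for every affine function $y^*$ with slope and intercept at most $4T^2$ in norm, and every interval $I\subset[0,T]$ of length $1/20$, some $(t,y)\in\Pi$ has $t\in I$ and $\|y-y^*(t)\|\le w$. A family of $T^C$ affine functions approximates each such $y^*$ to within $1/2$ on $[0,T]$, and each $I$ contains an interval $[i/40,(i+1)/40]$ with $i$ an integer. So $H$ holds if $T^C$ fixed tubes of volume $v_m(w/2)^m/40$ all meet $\Pi$, and
\begin{equation}\label{holes}
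\P(H^c)\le T^C\exp(-\sqrt M/C).
\end{equation}

Assume $H$, and consider a chain from $(0,0)$ to $(T,0)$ with energy at most $2T^2$, for example an optimal one. The line through any long step has slope and intercept at most $4T^2$. Divide a long step of duration $s$ into $\lceil5s\rceil\le6s$ equal parts. Pick a point of $\Pi$ within time $1/40$ of each division time and within height $w$ of the line. The new durations lie in $[1/9,1/4]$. By \eqref{shear}, the energy grows by at most $6s\cdot18w^2=Ms$, which is the penalty we no longer pay. We obtain an admissible chain whose action is at most the original penalized action.

Thus $A_T=A^M_T$ on $H$. If we first delete the interior points with times in $[0,1]\cup[T-1,T]$, the first and last steps become long and are subdivided. This gives, on $H$, an admissible chain with the required end durations and with action at most $A^M_T+8M$.

\medskip\noindent{\em Step 4: conclusion.}
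The difference $A^{2M}_T-A^M_T$ lies in $[0,3MT]$ and vanishes on $H$. Taking $T=M^6$ in \eqref{alex} and \eqref{holes} gives $\Psi_{2M}-\Psi_M\le C/M$. So $\Psi_M$ increases to a finite limit $\Psi(a,b)$, with $\Psi(a,b)-\Psi_M\le C/M$. For a given large $T$, take $M=T^{1/4}$ and $u=T^{7/8}$, and combine \eqref{conc}, \eqref{alex} and Step~3.
\end{proof}

\begin{lem}\label{lem:psi}
Let $\mu_d=\Psi(1,0)$.
\begin{enumerate}
\item[(i)] $\Psi(\sigma a,\sigma b)=\sigma\Psi(a,b)$ for $\sigma>0$.
\item[(ii)] $(b'-b)/96\le\Psi(a,b)-\Psi(a,b')\le(b'-b)/24$ for $b\le b'$.
\item[(iii)] $\mu_d\ge(d-1)/(4\pi e)$, and $\mu_d\sim d/(4\pi e)$ as $d\to\infty$.
\item[(iv)] $\Psi(a,b)\to-b/24$ as $a\to0$, uniformly for bounded $b$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is the scaling used above. The upper bound in (ii) holds because $\sum s_j^3\le T$. For the lower bound, take an optimal chain for $b$. After deleting points, we may assume that any two consecutive durations satisfy $s+s'>1$. Then $s^3+s'^3\ge(s+s')/4$, so $\sum s_j^3\ge(T-1)/4$, and we use this chain as a competitor for $b'$.

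Now take $(a,b)=(1,0)$. Let $W$ be the sum of $\exp(mt_k/2-2\pi eQ)$ over all admissible chains that start at $(0,0)$ and end at a point of $\Pi$. By the Mecke formula, $\E W=\sum_{k\ge1}q^k$, where
\[
q=\int_0^1\int_{\R^m}e^{ms/2-\pi e\|y\|^2/s}\,{\rm d}y\,{\rm d}s=\int_0^1(se^{s-1})^{m/2}\,{\rm d}s<1.
\]
So $W$ is finite. Dropping the last step of an optimal chain gives $W\ge\exp(m(T-1)/2-2\pi eA_T)$, and hence $\mu_d\ge m/(4\pi e)$.

For an upper bound, let $a+b=1$ and $0<\eta\le1/2$. From the current point $(t,y)$, move to the point of $\Pi$ with time in $(t+1-\eta,t+1]$ whose height is closest to $y$. The slabs examined are disjoint. The height increments are therefore independent and centered, with second moment $a\Gamma(1+2/m)(\eta v_m)^{-2/m}$. Stop on passing time $T-T^{2/3}$, and reach $(T,0)$ by one long step, whose expected penalized action is $O(MT^{2/3})$. Letting $T\to\infty$ and then $M\to\infty$ gives
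\[
-\frac b{24}\le\Psi(a,b)\le\frac{a\,\Gamma(1+2/m)}{2(1-\eta)^2(\eta v_m)^{2/m}}-\frac{(1-\eta)^2b}{24}.
\]
By (i) this holds for all $(a,b)$, and (iv) follows. Taking $\eta=1/m$ and using $v_m^{2/m}\sim2\pi e/m$ completes (iii).
\end{proof}

Comparing both $(a,b)$ and $(a',b')$ with $(a',ba'/a)$, parts (i) and (ii) give
\begin{equation}\label{psilip}
|\Psi(a,b)|\le C(a+b),\qquad|\Psi(a',b')-\Psi(a,b)|\le C(a+b)\,|a'/a-1|+|b'-b|.
\end{equation}

\subsection{The corrected metric on a surface}\label{sec:metric}

The rest of Section~\ref{sec:exact} assumes the following, which implies Properties~\ref{pro:reach} and~\ref{pro:mass}.

\begin{pro}\label{pro:smooth}
The set $S$ is a compact and connected $d$-dimensional $C^3$ submanifold without boundary, and $P$ has a positive Lipschitz density $f$ with respect to its volume measure.
\end{pro}

To cover nearest-neighbor graphs, we let the radius vary. Fix a positive Lipschitz function $g$ on $S$ and put $\rho(x)=rg(x)$. A \emph{path through} $\cY\subset S$ is a polygonal line with endpoints in $S$ and interior vertices in $\cY$, each of whose edges $[x,x']$ has length at most $\max(\rho(x),\rho(x'))$. Let $\Delta_\rho(x,x')$ be the least length of a path through $\cX$ from $x$ to $x'$. The ball graph is the case $g=1$.

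Fix $\alpha>0$. For a sufficiently large constant $C_0$, we assume that
\begin{equation}\label{range}
C_0(\log n/n)^{1/d}\le r\le n^{-\alpha},\qquad\text{and we put}\qquad\omega=r+(nr^d)^{-1/m}.
\end{equation}
Constants now depend only on $(S,f,g,\alpha)$. We take $n$ large, so that $\omega$ is small.

For a unit tangent vector $u$ at $x$, let $\kappa(x,u)=\|\II_x(u,u)\|$, where $\II$ is the second fundamental form. This is the curvature in $\R^D$ of the geodesic through $x$ in the direction $u$. Define
\[
\psi(x,u)=\Psi\Big(\big(nf(x)\rho(x)^d\big)^{-2/m},\ \rho(x)^2\kappa(x,u)^2\Big).
\]
The \emph{corrected length} of a curve $\gamma$ on $S$ is $\int(1+\psi(\gamma,\dot\gamma))$. The \emph{corrected metric} $\delta_\psi(x,x')$ is its infimum over curves from $x$ to $x'$. By \eqref{psilip},
\begin{equation}\label{lip}
|\psi|\le C\omega^2,\qquad|\psi(x,u)-\psi(x',u')|\le C\omega^2\big(\|x-x'\|+\|u-u'\|\big).
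\end{equation}

\begin{lem}\label{lem:local}
Let $p,q\in S$ with $0<\ell=\delta(p,q)\le1/C$. Let $u$ be the direction of the projection of $q-p$ on the tangent space at $p$. Then
\[
\big|\delta_\psi(p,q)-\ell(1+\psi(p,u))\big|\le C\omega^2(\omega+\ell)\ell.
\]
\end{lem}

\begin{proof}
By \eqref{lip}, only curves $\gamma$ of length $\ell'\le(1+C\omega^2)\ell$ matter. Let $u_0=(q-p)/\|q-p\|$, so that $\|u_0-u\|\le C\ell$. For such a curve, \eqref{chord} gives
\[
\int\|\dot\gamma-u_0\|^2=2(\ell'-\|q-p\|)\le C(\omega^2+\ell^2)\ell.
\]
By \eqref{lip} and the Cauchy--Schwarz inequality, its corrected length is $\ell'(1+\psi(p,u))+O(\omega^2(\omega+\ell)\ell)$. The least possible value of $\ell'$ is $\ell$.
\end{proof}

\subsection{Approximation}\label{sec:approx}

The correction $\delta_\psi-\delta$ is $O(\omega^2)$. Our main result says that it accounts for all of the error at that order.

\begin{thm}\label{thm:main}
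Assume Property~\ref{pro:smooth} and \eqref{range}. With probability at least $1-C/n$,
\[
|\Delta_\rho(x,x')-\delta_\psi(x,x')|\le C\omega^{2+1/112},\quad\forall x,x'\in S.
\]
\end{thm}

We first treat one pair of points at an intermediate distance $L$. Put
\[
T=\omega^{-1/7},\qquad L=Tr.
\]
Since $r\le\omega$, we have $T\le r^{-1/7}\le n^{1/3}$ and $L\le r^{6/7}\le1/T$. In particular, $1/L$ is at least a fixed power of $n$. A path from $p$ to $q$ has \emph{short ends} if its first and last edges have lengths at most $\rho(p)/3$ and $\rho(q)/3$, respectively.

\begin{lem}\label{lem:block}
Let $\cY$ be a Poisson process on $S$ with intensity $n'f$, where $|n'/n-1|\le1/T$. Let $p,q\in S$ with $L/2\le\delta(p,q)\le2L$. With probability at least $1-\exp(-T^{1/8}/C)$:
\begin{enumerate}
\item[(a)] every path through $\cY$ from $p$ to $q$ has length at least $\delta_\psi(p,q)-C\omega^2LT^{-1/8}$;
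\item[(b)] some such path has short ends and length at most $\delta_\psi(p,q)+C\omega^2LT^{-1/8}$.
\end{enumerate}
Both events depend only on $\cY\cap B(p,4L)$.
\end{lem}

\begin{proof}
The last assertion holds because only paths of length at most $3L$ are involved. Let $\ell$, $u$ and $u_0$ be as in Lemma~\ref{lem:local} and its proof, and let $\kappa=\kappa(p,u)$. Identify the tangent space at $p$ with $\R\times\R^m$, so that $p$ is the origin and $u=(1,0)$. Then $q$ projects to a point $(t_q,0)$. Near $p$, the surface is the graph of a map $\phi$ into the normal space, with $D\phi(z)=\II_p(z,\cdot)+O(\|z\|^2)$.

\medskip\noindent{\em Step 1: length is action.}
Let $\beta=T^2\omega$, so that $L\le\beta$ and $\beta^3=\omega^2/T$. Call a polygonal line from $p$ to $q$, with vertices in $S\cap B(p,4L)$, \emph{regular} if the projections $(t_j,y_j)$ of its vertices have increasing times and slopes $O(\beta)$. Along the projected line $z(t)=(t,y(t))$, we then have $\|y\|=O(\beta L)$, and so
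\[
\frac{\rm d}{{\rm d}t}\phi(z(t))=t\,\II_p(u,u)+O(\beta^2).
\]
With $s_j=t_j-t_{j-1}$ and $\bar t_j=(t_{j-1}+t_j)/2$, the $j$th edge therefore has length
\begin{equation}\label{edge}
s_j\Big(1+\frac{\|y_j-y_{j-1}\|^2}{2s_j^2}+\frac{\kappa^2\bar t_j^2}2+O(\beta^3)\Big).
\end{equation}
Since $\sum s_j\bar t_j^2=t_q^3/3-\sum s_j^3/12$, the total length is
\[
t_q+\frac{\kappa^2t_q^3}6+\cA+O(\beta^3L),\qquad\text{where}\quad\cA=\sum_j\Big(\frac{\|y_j-y_{j-1}\|^2}{2s_j}-\frac{\kappa^2s_j^3}{24}\Big).
\]
Apply this to finer and finer polygons inscribed in the lift of the segment $[0,t_q]\times\{0\}$, for which $\cA\to0$. Apply it also to those inscribed in the shortest path from $p$ to $q$, which are regular because that path has bounded curvature, and for which $\liminf\cA\ge0$. Together these give $\ell=t_q+\kappa^2t_q^3/6+O(\beta^3L)$. Hence every regular line has length
\begin{equation}\label{action}
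\ell+\cA+O(\omega^2L/T).
\end{equation}

\medskip\noindent{\em Step 2: comparison with the directed model.}
For a large constant $K$, put $\nu_\pm=nf(p)(1\pm K/T)$ and $R_\pm=\rho(p)(1\pm K/T)$. The projection of $\cY\cap B(p,4L)$ is a Poisson process with intensity $nf(p)(1+O(1/T))$, on a region that contains the disc of radius $3L$. We may thus couple it with homogeneous Poisson processes $\Pi_\pm$ of intensities $\nu_\pm$, so that it is contained in $\Pi_+$ and contains the points of $\Pi_-$ in that disc.

Divide all coordinates by $R_\pm$. Chains in $\Pi_\pm$ with durations at most $R_\pm$ become the admissible chains of the model with $a_\pm=(\nu_\pm R_\pm^d)^{-2/m}$ and $b_\pm=\kappa^2R_\pm^2$. Their action is $\cA/R_\pm$, and the time horizon is $t_q/R_\pm\asymp T$. By \eqref{psilip}, $t_q\Psi(a_\pm,b_\pm)=\ell\psi(p,u)+O(\omega^2L/T)$. By Lemma~\ref{lem:local}, this equals $\delta_\psi(p,q)-\ell+O(\omega^2L/T)$.

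Proposition~\ref{prp:model} now gives the following, with the stated probability. Every chain in $\Pi_+$ from $(0,0)$ to $(t_q,0)$ with durations at most $R_+$ satisfies
\begin{equation}\label{Alow}
\ell+\cA\ge\delta_\psi(p,q)-C\omega^2LT^{-1/8}.
\end{equation}
Some chain in $\Pi_-$ with the same endpoints, durations at most $R_-$, and end durations in $[R_-/9,R_-/4]$, satisfies
\begin{equation}\label{Aup}
\ell+\cA\le\delta_\psi(p,q)+C\omega^2LT^{-1/8}.
\end{equation}

Very short steps may be steep, so we merge them. Numbers in $[0,R]$ with sum at least $r/T$ can be split into consecutive groups with sums in $[r/T,R+2r/T]$: close a group as soon as its sum reaches $r/T$, and add what is left to the last group.

\medskip\noindent{\em Step 3: proof of (a).}
We may assume that the path has length $\Lambda\le(1+C\omega^2)\ell$. Its edges then have length at most $\rho(p)(1+CL)$. Group them into pieces with lengths $\ell_j\in[r/T,R_+]$, and let $w_j$ be the displacement of piece $j$. The terms of
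\[
\sum_j\big(\ell_j-\langle w_j,u_0\rangle\big)=\Lambda-\|q-p\|\le C(\omega^2+L^2)L\le CT^3\omega^2r
\]
are nonnegative, so $\langle w_j,u_0\rangle\ge(1-C\beta^2)\ell_j$. As $\|w_j\|\le\ell_j$, each $w_j$ makes an angle $O(\beta)$ with $u_0$, and hence with $u$. Replacing the pieces by their chords gives a regular line that is no longer than the path. It projects to a chain in $\Pi_+$ with durations at most $R_+$. Now use \eqref{action} and \eqref{Alow}.

\medskip\noindent{\em Step 4: proof of (b).}
The chain in \eqref{Aup} has energy at most $C\omega^2L$. Keep its first and last steps, and merge the others into steps with durations in $[r/T,R_-+2r/T]$. Neither the energy nor $\cA$ increases. All slopes are now at most $C(\omega^2LT/r)^{1/2}=CT\omega$. So the chain lies in the disc, and it lifts to a regular line with interior vertices in $\cY$. By \eqref{edge}, the edges have lengths $s_j(1+O(\beta^2))$, and $\beta^2=o(1/T)$. If $K$ is large enough, the line is therefore a path with short ends. Now use \eqref{action} and \eqref{Aup}.
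\end{proof}

When $nr^d$ is only a power of $\log n$, the probability in Lemma~\ref{lem:block} need not allow a union bound over $S$. We show instead that a path meets few of the places where the lemma fails.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cY_\pm$ consist of the first $N_\pm$ terms of the infinite sequence $X_1,X_2,\dots$, where the $N_\pm$ are Poisson with means $n\pm n^{2/3}$ and independent of that sequence. Lemma~\ref{lem:block} applies to both processes, and $\cY_-\subset\cX\subset\cY_+$ with probability at least $1-1/n$.

\medskip\noindent{\em Lower bound.}
Let $Z$ be a maximal $(L/10)$-separated subset of $(S,\delta)$. It has at most $CL^{-d}$ points, and at most $C$ of them lie in any ball of radius $10L$. Call $z\in Z$ \emph{bad} if (a) fails, for the process $\cY_+$, for some $p,q\in\cY_+$ with $\delta(z,p)\le L/10$ and $L/2\le\delta(p,q)\le2L$. This depends only on $\cY_+\cap B(z,5L)$.

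One of the two terms of $\omega$ is at least $\omega/2$, so $nr^d\le(2/\omega)^m$ or $n\le(2/\omega)^{1/\alpha}$. In both cases $nL^d\le T^C$. By the Mecke formula,
\[
\P(z\text{ is bad})\le C(nL^d)^2\exp(-T^{1/8}/C)\le\exp(-T^{1/8}/C').
\]
Let $J_0=\lceil K/L\rceil$, with $K$ a large constant. Call \emph{itinerary} a sequence of at most $J_0$ distinct points of $Z$ with consecutive terms within $2L$ of each other. There are at most $C^{J_0}$ ways to choose an itinerary and a subset of its terms. Among any $j$ terms, at least $j/C$ are mutually more than $10L$ apart, and these are bad independently. The probability that some itinerary has at least $J_0T^{-1/16}$ bad terms is therefore at most
\[
C^{J_0}\exp(-J_0T^{1/16}/C)\le e^{-J_0}\le1/n.
\]
Assume from now on that there is no such itinerary.

By \eqref{chord} and \eqref{lip}, any path between any $p,q\in S$ has length at least
\begin{equation}\label{crude}
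(1-Cr^2)\delta(p,q)\ge\delta_\psi(p,q)-C\omega^2\delta(p,q).
\end{equation}
Take a path through $\cX$ from $x$ to $x'$. We may assume that its length is at most $\delta_\psi(x,x')\le C$ and, by \eqref{crude}, that it has an interior vertex. Let $p_0$ be the first one. Given $p_i$, stop and put $J=i$ if the last interior vertex is within intrinsic distance $L$ of $p_i$. Otherwise let $p_{i+1}$ be the last interior vertex within that distance of $p_i$.

Edges have length $O(r)$, so $L/2\le\delta(p_i,p_{i+1})\le L$. Also $\delta(p_i,p_j)>L$ for $j\ge i+2$, and $J\le C/L$. The points of $Z$ nearest to the $p_i$ thus form an itinerary, if $K$ is large enough. So (a) applies to all but at most $J_0T^{-1/16}$ of the pieces from $p_i$ to $p_{i+1}$. Apply \eqref{crude} to the remaining pieces and to the two end pieces. By the triangle inequality for $\delta_\psi$, the path has length at least
\[
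\delta_\psi(x,x')-C\omega^2L\big(J_0T^{-1/8}+J_0T^{-1/16}+2\big)\ge\delta_\psi(x,x')-C\omega^2T^{-1/16}.
\]
This is the required bound, since $T^{-1/16}=\omega^{1/112}$.

\medskip\noindent{\em Upper bound.}
Assume the event of Theorem~\ref{thm:upper} for the radius $r_0=\min\rho/4$. If $\delta(x,x')\le2L$, then
\[
\Delta_\rho(x,x')\le\Delta_{r_0}(x,x')\le\delta_\psi(x,x')+C\omega^2L(\log n)^2,
\]
which suffices because $TL(\log n)^2\le r^{5/7}(\log n)^2\le1$. On the same event, any $p,q$ with $L/2\le\delta(p,q)\le2L$ are joined by a path through $\cX$ with short ends and length at most $CL$. We call it a fallback path.

Fix $x,x'$ with $\delta(x,x')\ge L$. Take a curve joining them whose corrected length is within $\omega^3L$ of the infimum; each of its subarcs then has the same property. Cut it at points $x=p_0,\dots,p_J=x'$ into arcs of equal corrected length, lying in $[3L/4,3L/2]$. Then $J\le C/L$, and
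\[
\delta(p_i,p_{i+1})\le2L,\qquad\delta(p_i,p_j)\ge|i-j|L/2,\qquad\sum_i\delta_\psi(p_i,p_{i+1})\le\delta_\psi(x,x')+\omega^3L.
\]
Say that $i$ \emph{fails} if (b) fails for $(p_i,p_{i+1})$ and $\cY_-$. On $S$, the Euclidean distance is at least $\delta/C$. So there is a constant integer $K'$ such that the indices in a residue class modulo $K'$ fail independently. Let $j=\lceil\omega^3/L\rceil$ and $j'=\lceil j/K'\rceil$. Since $J/j'\le C\omega^{-3}=CT^{21}$, the probability of at least $j$ failures is at most
\[
K'\big((eJ/j')\exp(-T^{1/8}/C)\big)^{j'}\le K'\exp(-jT^{1/8}/C')\le K'\exp(-L^{-1/168}/C'),
\]
where we used $j\ge(\omega^3/L)^{1/168}=T^{-1/8}L^{-1/168}$. This decays faster than any power of $n$.

Otherwise there are at most $\omega^3/L$ failures. Use fallback paths for these indices and the paths of (b) for the others. Concatenate them and delete the junctions $p_i$. This does not increase the length, and each new edge has length at most $2\rho(p_i)/3$, so it is allowed. We obtain a path through $\cX$ with short ends and length at most
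\[
\delta_\psi(x,x')+C\omega^2T^{-1/8}+C\omega^3.
\]
By a union bound, with probability at least $1-1/n$ this holds for all such pairs in an $r^3$-net of $S$ with at most $Cn^3$ points. Because the ends are short, we can move the endpoints from the net to any $x,x'$ with $\delta(x,x')\ge2L$, at a cost of $Cr^3$.
\end{proof}

\begin{rem}
The exponent $1/112$ is not meant to be sharp, and we do not determine the order of the remainder. We also have no closed form for $\Psi$. Surfaces with boundary are covered by Theorem~\ref{thm:upper} when they have positive reach, but not by Theorem~\ref{thm:main}.
\end{rem}

\subsection{The choice of a graph}\label{sec:conseq}

We begin with fixed endpoints, which gives \eqref{intro}.

\begin{cor}\label{cor:pair}
In the setting of Theorem~\ref{thm:main}, fix $x\ne x'$ in $S$. Then
\[
\Delta_\rho(x,x')=\delta(x,x')+\inf_\gamma\int\psi(\gamma,\dot\gamma)+o_P(\omega^2),
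\]
where the infimum is over the shortest paths on $S$ from $x$ to $x'$.
\end{cor}

\begin{proof}
It suffices to prove this for $\delta_\psi$, where the upper bound is immediate. Let $\gamma_n$ have corrected length within $\omega^3$ of $\delta_\psi(x,x')$, and parameterize it on $[0,1]$ at constant speed. Then $\Lambda(\gamma_n)\to\delta(x,x')$. Any subsequence has a further subsequence that converges uniformly to a shortest path $\gamma$ of constant speed. The derivatives converge weakly in $L^2$, and their norms converge to that of $\dot\gamma$, so they converge strongly. By \eqref{lip}, the integrals of $\psi$ along $\gamma_n$ and along $\gamma$ differ by $o(\omega^2)$. Finally, $\Lambda(\gamma_n)\ge\delta(x,x')$.
\end{proof}

For the ball graph and a unique shortest path $\gamma$, Lemma~\ref{lem:psi} makes the two extreme regimes explicit:
\[
\Delta_r(x,x')-\delta(x,x')=
\begin{cases}
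(nr^d)^{-2/m}\big(\mu_d\int_\gamma f^{-2/m}+o_P(1)\big),&\text{if }nr^{2d-1}\to0;\\[3pt]
-r^2\big(\frac1{24}\int_\gamma\kappa^2+o_P(1)\big),&\text{if }nr^{2d-1}\to\infty.
\end{cases}
\]
In particular, when $r$ is a large constant multiple of $(\log n/n)^{1/d}$, the scaling used for roadmaps by Karaman and Frazzoli (2011), the error decays exactly like $(\log n)^{-2/(d-1)}$.

Next we optimize over the radius, which may even depend on the sample.

\begin{cor}\label{cor:best}
Assume Property~\ref{pro:smooth}, and let $\chi(x,u)=f(x)^{2/m}\kappa(x,u)^2$. If $\chi$ is not constant, then with probability tending to one,
\[
C^{-1}n^{-2/(2d-1)}\le\inf_{r>0}\max_{i,j}|\Delta_r(X_i,X_j)-\delta(X_i,X_j)|\le Cn^{-2/(2d-1)}.
\]
If $\chi$ is constant, as for the uniform distribution on a sphere, the infimum is $O_P(n^{-(2+1/112)/(2d-1)})$.
\end{cor}

\begin{proof}
For a constant $\theta>0$, define $r$ by $(nr^{2d-1})^{2/m}=\theta$. Then $\omega\asymp r\asymp n^{-1/(2d-1)}$, so Theorem~\ref{thm:main} gives the upper bound. Moreover,
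\[
\psi=r^2\theta^{-1}f^{-2/m}\,\Psi(1,\theta\chi).
\]
By Lemma~\ref{lem:psi}, $\Psi(1,\cdot)$ is strictly decreasing and has a unique zero $b^*>0$. If $\chi$ is constant, it is positive, because a compact submanifold without boundary is not affine. The choice $\theta=b^*/\chi$ then gives $\psi=0$, which proves the last assertion.

Otherwise choose $\theta$ with $\theta\min\chi<b^*<\theta\max\chi$. Then $\psi/r^2$ is a continuous function that does not depend on $n$ and takes both signs. Apply Lemma~\ref{lem:local} with $\ell$ near a small constant. It gives two fixed nonempty open subsets of $S\times S$ on which $\delta_\psi-\delta\ge r^2/C$ and $\delta_\psi-\delta\le-r^2/C$, respectively. With probability tending to one, each contains a pair of sample points, and by Theorem~\ref{thm:main} the same inequalities hold for $\Delta_r-\delta$, with a larger $C$. The graph distance is nonincreasing in the radius. So the first pair gives the lower bound for all smaller radii, and the second pair gives it for all larger radii.
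\end{proof}

Finally, let $\Delta^{(k)}$ be the distance in the graph that joins two sample points when one is among the $k$ nearest neighbors of the other, with edges weighted by their length.

\begin{cor}\label{cor:knn}
Assume Property~\ref{pro:smooth}. Put $r=(k/n)^{1/d}$ and $g=(v_df)^{-1/d}$, and assume \eqref{range}. With probability at least $1-C/n$,
\[
\max_{i,j}|\Delta^{(k)}(X_i,X_j)-\delta_\psi(X_i,X_j)|\le C\omega^2\big(\omega^{1/112}+\sqrt{\log n/k}\big).
\]
Here $\omega=r+k^{-1/m}$ and $\delta_\psi=\big(1+\mu_d(v_d/k)^{2/m}+O(r^2)\big)\delta$.
\end{cor}

\begin{proof}
We have $P(B(x,s))=v_df(x)s^d(1+O(s))$, uniformly in $x\in S$. Let $\zeta=K(r+\sqrt{\log n/k})$, with $K$ a large constant; then $\zeta\le1/2$ if $C_0$ is large. By Chernoff's bound, with probability at least $1-1/n$, every $X_i$ has its $k$th neighbor at a distance between $(1-\zeta)\rho(X_i)$ and $(1+\zeta)\rho(X_i)$. In that case $\Delta_{(1+\zeta)\rho}\le\Delta^{(k)}\le\Delta_{(1-\zeta)\rho}$ on the sample. Apply Theorem~\ref{thm:main} to both sides. By \eqref{psilip}, the factors $1\pm\zeta$ change $\psi$ by $O(\omega^2\zeta)$. The formula for $\delta_\psi$ follows from $nf\rho^d=k/v_d$ and Lemma~\ref{lem:psi}.
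\end{proof}

\begin{rem}
In the ball graph, zigzags stretch the metric by an amount that varies with the density. In the nearest-neighbor graph they stretch it by the constant factor $1+\mu_d(v_d/k)^{2/m}$, which only dilates the output of {\sf Isomap}. If $k$ is a power of $n$ with exponent slightly below $(d-1)/(2d-1)$, the error left after dividing by this factor is $O_P(n^{-2/(2d-1)-c})$ for some $c>0$.
\end{rem}

\section{Curvature-constrained shortest paths and their convergence}\label{sec:curv}

We recall the definitions of Arias-Castro and Le Gouic (2019) in Section~\ref{sec:curvdef}. In Section~\ref{sec:curvapprox} we find, up to a logarithm, the radii for which the graph version converges.

\subsection{The two semi-metrics}\label{sec:curvdef}

In this section $\kappa>0$ is a fixed number. Let $\delta_\kappa(x,x')$ be the infimum of the lengths of the curves in $S$ from $x$ to $x'$ with curvature at most $\kappa$. Consider consecutive vertices $x,y,z$ of a polygonal line, and let $\vartheta$ be the angle between $y-x$ and $z-y$. If $\vartheta\le\pi/2$, the curvature at $y$ is the inverse circumradius
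\begin{equation}\label{curv}
\curv(x,y,z)=\frac{2\sin\vartheta}{\|z-x\|}=\frac{2\|(y-x)\wedge(z-y)\|}{\|y-x\|\|z-y\|\|z-x\|},
\end{equation}
and otherwise it is infinite. Define $\Delta_{r,\kappa}$ like $\Delta_r$, using only lines with curvature at most $\kappa$ at every interior vertex. Both quantities are infinite when there is no feasible path.

\subsection{Approximation}\label{sec:curvapprox}

\begin{thm}\label{thm:curv}
Assume Property~\ref{pro:mass} only, and fix $x\ne x'$ in $S$. Let $r$ and $\sigma$ depend on $n$, with $r\le\sigma\to0$ and $nr^{2d-1}\sigma^{d-1}/\log n\to\infty$. Then, almost surely,
\[
\Delta_{r,\kappa+\sigma}(x,x')\to\delta_\kappa(x,x')\in(0,\infty].
\]
\end{thm}

A suitable $\sigma$ exists whenever $r\to0$ and $nr^{2d-1}/\log n\to\infty$.

\begin{proof}
Let $\gamma$ be a curve in $S$ from $x$ to $x'$ with curvature at most $\kappa$. Apply Lemma~\ref{lem:tube} with $h=\sigma r^2/K$, for a large constant $K$. The failure probabilities are summable, so almost surely we obtain, for all large $n$, a line of length at most $(1+o(1))\Lambda(\gamma)$.

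To bound its curvature, let $w,w'$ be consecutive chords of $\gamma$ in that construction, over times $s,s'\in[r/10,r/3]$. Since $w/s$ and $w'/s'$ are averages of $\dot\gamma$, they differ by at most $\kappa(s+s')/2$. Hence $\|w\wedge w'\|\le\kappa ss'(s+s')/2$. Moving the three vertices by at most $h$ adds at most $Crh$ to this norm, and the turning angle stays below $\pi/2$. By \eqref{arc}, the sides of the new triangle are $s$, $s'$ and $s+s'$, up to factors $1+O(\kappa^2r^2+h/r)$. By \eqref{curv}, the curvature is at most
\[
\kappa+C(\kappa^3r^2+\kappa h/r+h/r^2)\le\kappa+\sigma
\]
for large $n$. Letting $\gamma$ run through a minimizing sequence gives $\limsup\Delta_{r,\kappa+\sigma}(x,x')\le\delta_\kappa(x,x')$.

Conversely, suppose that along a subsequence there are feasible lines $p_n$ whose lengths tend to $\ell<\infty$. By \eqref{curv}, the turning angle between edges of lengths $s,s'$ is at most $(\kappa+o(1))(s+s')/2$, uniformly over vertices. Parameterize $p_n$ by arc length, and extend $\dot p_n$ by its last value. Summing over vertices gives
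\[
\|\dot p_n(t)-\dot p_n(t')\|\le(\kappa+o(1))(|t-t'|+r).
\]
Along a further subsequence, $\dot p_n$ converges on a countable dense set of times. By the last display it then converges uniformly on $[0,\ell]$, to a $\kappa$-Lipschitz function $v$ with $\|v\|=1$. The curve $t\mapsto x+\int_0^tv$ has length $\ell$ and curvature at most $\kappa$, and it ends at $x'$. It lies in $S$, because $S$ is closed and $p_n$ is within $r$ of $S$. Therefore $\delta_\kappa(x,x')\le\ell$.
\end{proof}

Only the logarithm in the condition on $r$ could be improved.

\begin{prp}
Suppose $P(B(x,s))\le\lambda's^d$ for all $x\in\R^D$ and $s>0$, and suppose $\lambda'\kappa^{d-1}nr^{2d-1}\le2^{-d-2}$. For $n$ large, with probability at least $1-1/n$, we have $\Delta_{r,\kappa}(x,x')=\infty$ for all $x,x'\in S$ with $\|x-x'\|\ge6r\log n$.
\end{prp}

\begin{proof}
By \eqref{curv}, a feasible line has turning angles $\vartheta\le\pi/2$ with $\sin\vartheta\le\kappa r$. Given two consecutive vertices, the next one is therefore within $\kappa r^2$ of a given segment of length $r$. That region is covered by $2/(\kappa r)$ balls of radius $2\kappa r^2$, so its probability is at most $2^{d+1}\lambda'\kappa^{d-1}r^{2d-1}\le1/(2n)$.

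Let $k=\lceil3\log_2n\rceil+1$. A feasible line with $k$ edges turns by $O(k\kappa r)=o(1)$ in total, so its vertices are distinct. The expected number of such lines with all vertices in $\cX$ is thus at most $n^22^{-(k-1)}\le1/n$. A feasible line between points at distance at least $6r\log n$ has at least $k+2$ edges, so it would contain one of them.
\end{proof}

\section*{References}
\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt}
\item Aamari, E., C. Berenfeld, and C. Levrard (2023). Optimal reach estimation and metric learning. \emph{Annals of Statistics} 51.
\item Aaron, C. and O. Bodart (2018). Convergence rates for estimators of geodesic distances and Fr\'echet expectations. \emph{Journal of Applied Probability} 55.
\item Alexander, K. S. (1993). A note on some rates of convergence in first-passage percolation. \emph{Annals of Applied Probability} 3.
\item Arias-Castro, E. and P. A. Chau (2020). Minimax estimation of distances on a surface and minimax manifold learning in the isometric-to-convex setting. arXiv:2011.12478.
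\item Arias-Castro, E., A. Javanmard, and B. Pelletier (2020). Perturbation bounds for Procrustes, classical scaling, and trilateration, with applications to manifold learning. \emph{Journal of Machine Learning Research} 21.
\item Arias-Castro, E. and T. Le Gouic (2019). Unconstrained and curvature-constrained shortest-path distances and their approximation. \emph{Discrete \& Computational Geometry} 62. arXiv:1706.09441.
\item Bakhtin, Y., E. Cator, and K. Khanin (2014). Space-time stationary solutions for the Burgers equation. \emph{Journal of the American Mathematical Society} 27.
\item Bernstein, M., V. de Silva, J. C. Langford, and J. B. Tenenbaum (2000). Graph approximations to geodesics on embedded manifolds. Technical report, Stanford University.
\item Boissonnat, J.-D., A. Lieutier, and M. Wintraecken (2019). The reach, metric distortion, geodesic convexity and the variation of tangent spaces. \emph{Journal of Applied and Computational Topology} 3.
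\item D\'iaz, J., D. Mitsche, G. Perarnau, and X. P\'erez-Gim\'enez (2016). On the relation between graph distance and Euclidean distance in random geometric graphs. \emph{Advances in Applied Probability} 48.
\item Dubin, K., C. Gorski, and M. Michelen (2026). The geometry of the giant component of random geometric graphs. arXiv:2606.01627.
\item Dubins, L. E. (1957). On curves of minimal length with a constraint on average curvature, and with prescribed initial and terminal positions and tangents. \emph{American Journal of Mathematics} 79.
\item Federer, H. (1959). Curvature measures. \emph{Transactions of the American Mathematical Society} 93.
\item Howard, C. D. and C. M. Newman (2001). Geodesics and spanning trees for Euclidean first-passage percolation. \emph{Annals of Probability} 29.
\item Hwang, S. J., S. B. Damelin, and A. O. Hero III (2016). Shortest path through random points. \emph{Annals of Applied Probability} 26.
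\item Karaman, S. and E. Frazzoli (2011). Sampling-based algorithms for optimal motion planning. \emph{International Journal of Robotics Research} 30.
\item Kesten, H. (1993). On the speed of convergence in first-passage percolation. \emph{Annals of Applied Probability} 3.
\item Last, G. and M. Penrose (2018). \emph{Lectures on the Poisson Process}. Cambridge University Press.
\item McDiarmid, C. (1989). On the method of bounded differences. In \emph{Surveys in Combinatorics}. Cambridge University Press.
\item Taupin, J. (2026). Estimation of conformal metrics. arXiv:2602.16466.
\item Tenenbaum, J. B., V. de Silva, and J. C. Langford (2000). A global geometric framework for nonlinear dimensionality reduction. \emph{Science} 290.
\end{list}

\end{document}
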